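# Simulated annealing samples sparse spin glasses and antiferromagnets up to the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cavity method predicts that local dynamics can sample a Gibbs measure on a sparse random graph whenever the associated tree model has non-reconstruction. We prove this for diluted spin glasses and for antiferromagnets on random regular graphs, at every degree and up to the exact threshold. The algorithm is simulated annealing with single-site updates. It reaches any inverse-polynomial total variation error in polynomial time. The models covered include the Viana–Bray and diluted $p$-spin models, max-XORSAT, max-LINSAT, the antiferromagnetic Potts model and the hard-core model.

## 1. Introduction

Mézard and Montanari [MM] identified the tree reconstruction threshold with the dynamical glass transition. Local algorithms are expected to equilibrate in polynomial time up to this point (see also [MS]).

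### Previous results

- **Max-LINSAT and max-XORSAT.** Jordan, Nguyen and Zhou [JNZ] and Augustino et al. [A+] gave *quantum* samplers up to the reconstruction threshold. The first paper asks for a matching classical guarantee. The second states one as its Conjecture 6.7.
- **Ising spin glasses.** For the Viana–Bray model of degree $d$, Glauber dynamics mixes rapidly for $\beta\le c/\sqrt d$, with constants $c<1$ [LMRW, EZ]. The threshold is asymptotically $1/\sqrt d$. In the dense Sherrington–Kirkpatrick model, annealing reaches criticality [HLY, DHMR].
- **Hard-core model.** On random $D$-regular graphs, Glauber dynamics mixes rapidly for fugacity $O(D^{-1/2})$ [C+, G+]. The reconstruction threshold is $(\log D)^{2+o(1)}$ [BST].
- **Antiferromagnetic Potts and Ising models.** Potts samplers on random regular graphs are known in the uniqueness regime [B+]. Bencs et al. [BHLLR] approximate the Ising partition function up to the Kesten–Stigum threshold, and [CWZ] gives related zero-freeness results. Random instances are not self-reducible, so counting does not automatically give sampling.
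- **Colourings.** Galanis and Zhang [GZ] sample $q$-colourings of $G(n,d/n)$ for $q\ge d/\log d$ and large $d$. They outline extensions to other symmetric models, including NAE-$k$-SAT for large $k$. Their argument uses the fast decay of tree correlations available at large parameters.

### What is new

We reach the exact threshold for the first four families with one classical algorithm. No parameter needs to be large, and the threshold need not be known explicitly.

We do not prove worst-case mixing at a fixed temperature, and our polynomial exponent is not explicit. We do not treat proper colourings, $k$-SAT, or exact Kesten–Stigum criticality.

### Method

The starting point is Efthymiou's proof of non-reconstruction for colourings of Galton–Watson trees [E], which builds on [BVVW]. There, a vertex with a well-behaved subtree and an *unbiasing boundary* damps correlations by a small factor, and every other vertex costs a factor 1. It then suffices to show that vertices of the first kind are plentiful.

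We use this idea for correlations in time. It shows that a product of $\log n$ centred spins is forgotten by the dynamics, up to any prescribed inverse-polynomial error. A cavity recursion then passes this bound down to products of fewer spins. Each round of the recursion multiplies the time scale by a constant, and $O(\log n)$ rounds suffice.

## 2. Models and results

Fix a spin set $\mathcal X$ of size $q\ge2$, a positive distribution $\pi$ on it, and an arity $k\ge2$. Let $\psi:\mathcal X^k\to[0,\infty)$ be a random weight function whose law is invariant under permuting its arguments. We assume that $\psi$ is *balanced*:
$$\mathbb E_{x\sim\pi^k}[\psi(x)\mid x_i]=1\quad\text{for every } i.$$
We also assume that its nonzero values lie in $[1/\kappa,\kappa]$, where the random variable $\kappa\ge1$ has all moments finite.

An instance $G$ has $n$ variables and $m$ factors. Each factor $a$ has $k$ *ports* and an independent copy $\psi_a$ of $\psi$. Port $p$ is attached to a variable $v(p)$ and reads $\sigma_p=\sigma_{v(p)}$. Writing $\sigma_a$ for the spins at the ports of $a$, set
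$$\mu_G(\sigma)=\frac1{Z_G}\prod_v\pi(\sigma_v)\prod_a\psi_a(\sigma_a).$$

The port map follows one of three rules. In the last two, $D\ge3$ and $d=D-1$.

- **Erdős–Rényi:** $m=dn/k+o(n)$, and ports are attached independently and uniformly.
- **Regular:** the map is uniform among $D$-to-one maps.
- **Gallager:** the variables form $k$ equal classes. The $i$-th ports of the factors are mapped $D$-to-one onto class $i$, uniformly and independently for each $i$.

In the Gallager ensemble, $i$-th ports have *type* $i$. Otherwise all ports have the same type.

On $\pi$-mean-zero functions define
$$(Af)(y)=\mathbb E_{x\sim\pi^k}[\psi(x)f(x_1)\mid x_2=y].$$
Put $b=d(k-1)$, and let $\rho_{\rm KS}$ be the spectral radius of $b\,\mathbb E[A\otimes A]$. We consider two classes of models.

**Spin glasses.** Here $\mathcal X$ is an abelian group, $\pi$ is uniform, $\psi>0$, and the law of $\psi$ is invariant under translating any one argument. All three ensembles are allowed.

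When $A\equiv0$ we also allow *twists* in the regular ensemble. Each variable independently draws an exchangeable $D$-tuple of permutations $g_p$ of $\mathcal X$, one for each of its ports, and $p$ reads $\sigma_p=g_p(\sigma_{v(p)})$. Twists are regarded as part of the port map.

**Antiferromagnets.** Here $k=2$, the ensemble is regular, $\psi$ is deterministic, and $A$ is negative semidefinite on $L^2(\pi)$. Moreover, some spin $0$ satisfies $\psi(0,x)>0$ for all $x$.

The associated tree is rooted at a variable. Each variable has Poisson$(d)$ child factors in the Erdős–Rényi case, and $d$ otherwise. Each factor has $k-1$ child variables. Weights and any twists are drawn as above. The root spin has law $\pi$. Given the parent spin $x_1$, the children of factor $a$ have law $\psi_a(x)\prod_{i\ge2}\pi(x_i)$. *Non-reconstruction* means
$$\mathbb E\big\|\mathbb P(\sigma_{\rm root}\in\cdot\mid\text{tree, weights, spins at depth }r)-\pi\big\|_1\longrightarrow0\quad(r\to\infty).\tag{NR}$$

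A *smooth path* is a family of models $(\pi_s,\psi_s)_{s\in[0,1]}$ within one class and ensemble. We require that it is $C^2$ in $s$ and that the zero set of $\psi_s$ does not depend on $s$. A single $\kappa$ with all moments finite must work for all $s$ and also bound $|\partial_s\psi_s|$ and $|\partial_s^2\psi_s|$. Each factor carries an independent copy of $(\psi_s)_s$.

A *Glauber update* resamples a uniformly chosen variable from its conditional law.

**Theorem 1.** Suppose every model on a smooth path satisfies (NR) and $\rho_{\rm KS}<1$. Start from $\mu_{G,0}$, and for $i=1,\dots,N$ perform one Glauber update for $\mu_{G,i/N}$. Let $\mu_G^{\rm alg}$ be the law of the output. For every $B$ there is $B'$ such that, for all large $n$ and all $N\ge n^{B'}$,
$$\mathbb E_G\|\mu_G^{\rm alg}-\mu_{G,1}\|_{\rm TV}\le n^{-B}.$$

Markov's inequality gives the corresponding statement for all but an inverse-polynomial fraction of instances. We may also condition on the graph being simple, since that event has probability bounded below.

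For a fixed channel on a regular tree, the Kesten–Stigum theorem [KS] says that (NR) forces $\rho_{\rm KS}\le1$. In that case the second hypothesis excludes only equality.

**Corollary 2.** Each of the following models has a polynomial-time sampler with expected total variation error at most $n^{-B}$, for any fixed $B$.

1. Any spin glass satisfying (NR) and $\rho_{\rm KS}<1$.
2. Max-$k$-LINSAT, max-$k$-XORSAT and the diluted $k$-spin model, for $k\ge3$, at every finite inverse temperature with non-reconstruction.
3. The Viana–Bray model, whenever $d\,\mathbb E\tanh^2(\beta\mathsf J)<1$.
4. The antiferromagnetic $q$-state Potts model on random $D$-regular graphs, for all $q\ge2$ and $\beta<\beta_{\rm rec}$.
5. The hard-core model on random $D$-regular graphs, for all fugacities $\lambda<\lambda_{\rm rec}$.

Here $\beta_{\rm rec}$ and $\lambda_{\rm rec}$ are the infima of the parameters at which (NR) fails. The couplings $\mathsf J$ may have any symmetric law with all exponential moments, such as a Gaussian.

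Item 2 includes every ensemble of [JNZ], whose column coefficients are twists. Item 1 gives the sampler predicted in [A+], with inverse-polynomial error, except when $k=2$ and $\rho_{\rm KS}=1$.

*Proof.* (1) Use the path $\psi_s=1+s(\psi-1)$. It starts at a product measure and has $A_s=sA$. On the tree, the spins are independent and uniform when the weights are not observed. Given the spins, the weights are independent with laws $(1-s+s\psi(\sigma_a))\,\mathbb P(d\psi)$. So the data at $s$ arise from the data at $1$ by replacing each weight with a fresh copy with probability $1-s$. Hence (NR) holds along the path.

(2) The weights are $w(x_1+\dots+x_k+y)$, with $w>0$ of mean one and $y$ uniform, or $1+\tanh(\beta\mathsf J)\prod_i x_i$. In both cases $A=0$ when $k\ge3$.

(3) For binary symmetric channels with edge correlations $\theta_e$, the mutual information between the root and level $r$ is at most $\sum_w\prod_{e\in\text{path to }w}\theta_e^2$, summed over that level [EKPS]. The expectation of this sum is $\rho_{\rm KS}^r$, where $\rho_{\rm KS}=d\,\mathbb E\tanh^2(\beta\mathsf J)$. So (NR) holds.

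(4) Here $A=-\frac{1-e^{-\beta}}{q-1+e^{-\beta}}I$, so $\rho_{\rm KS}$ is strictly increasing in $\beta$. By [KS] it is below $1$ for $\beta<\beta_{\rm rec}$. Anneal from $\beta=0$.

(5) For $\alpha\in(0,1/2)$ take
$$\pi(1)=\alpha,\quad\psi(0,0)=\frac{1-2\alpha}{(1-\alpha)^2},\quad\psi(0,1)=\frac1{1-\alpha},\quad\psi(1,1)=0.$$
This is the hard-core model with $\lambda=\alpha(1-\alpha)^{D-1}/(1-2\alpha)^D$, and $A=-\alpha/(1-\alpha)$. Argue as in (4). Start at a fugacity below $1/(2D)$, where Glauber dynamics mixes in $O(n\log n)$ steps by Dobrushin's condition. ∎

**Conventions.** Put $J=\lceil\ln n\rceil$. *Negligible* means $n^{-\omega(1)}$. The letter $C$ denotes constants depending only on the model. Constants in $O(\cdot)$ may also depend on auxiliary parameters.

Sections 3–5 concern a single model on the path. Their estimates are uniform in $s$, because the model enters only through $\min\pi$, the moments of $\kappa$, the basis chosen in Section 5, and the rate in (NR). That rate is uniform by Dini's theorem, since the expression in (NR) is continuous in $s$ and non-increasing in $r$.

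## 3. A cavity inequality for the dynamics

Let $\mu$ be a Gibbs measure, and consider functions on its support. Let $E_v$ be conditional expectation given all spins except $\sigma_v$, and put $L=\sum_v(I-E_v)$. The Dirichlet form is
$$\mathcal E(g)=\mu(gLg)=\sum_v\min_{g'}\mu\big((g-g')^2\big),\tag{1}$$
where the $v$-th minimum is over functions not depending on $\sigma_v$.

The resolvent $R_t=(I+tL)^{-1}$ is a reversible Markov kernel. It runs continuous-time Glauber dynamics for an exponential time of mean $t$. Write $f^\circ=f-\mu(f)$ and define
$$\mathcal N_t(f)=\mu(f^\circ R_tf^\circ)=\max\{\operatorname{Cov}(f,g)^2:\ \mu(g^2)+t\mathcal E(g)\le1\}.\tag{2}$$
This nonnegative quadratic form is the autocorrelation of $f$ at time scale $t$. Since $I-R_t=tLR_t$,
$$\mu\big((R_tf^\circ)^2\big)+t\mathcal E(R_tf^\circ)=\mathcal N_t(f)\le\operatorname{Var}f.\tag{3}$$

Now obtain $H$ from $G$ by deleting a set $F$ of factors and at most one variable $v$, all of whose factors lie in $F$. Let $W=\prod_{a\in F}\psi_a$, and let $\hat E$ average over $\sigma_v\sim\pi$. Suppose that $W\le\Lambda$, and that $\pi(0)W\ge1/\Lambda$ whenever $\sigma_v=0$. If no variable is deleted, let $\hat E$ be the identity and suppose $1/\Lambda\le W\le\Lambda$.

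Write $\mu,R,\mathcal N$ for $\mu_H,R_t^H,\mathcal N_t^H$. For a function $f$ on $G$ put
$$w=\hat EW,\qquad z=\mu(w),\qquad c=\mu_G(f),\qquad u=\hat E[fW]-cw.$$
Then $\mu(u)=0$ and $w,z\in[1/\Lambda,\Lambda]$.

**Lemma 3.** For $t\ge1$ and $0<\tau\le1$, with $K=C\Lambda^C$,
$$\mathcal N^G_{t/\tau}(f)\le\mu\!\left(\frac{(Ru)^2}{z\,Rw}\right)+K\sqrt\tau\,\mathcal N(u)+\frac{K\|f\|_\infty^2}{\sqrt t}.\tag{4}$$
In particular, after enlarging $K$,
$$\mathcal N^G_{t/\tau}(f)\le K\big(\mathcal N(u)+\|f\|_\infty^2/\sqrt t\big).\tag{5}$$

*Proof.* Take $g$ with $\mu_G(g^2)+(t/\tau)\mathcal E_G(g)\le1$. Let $g_0$ be $g$ evaluated at $\sigma_v=0$, or $g$ itself if no variable is deleted.

We have $\mu_G(0,\sigma)\ge\Lambda^{-2}\mu(\sigma)$, so (1) gives $t\mathcal E_H(g_0)\le\Lambda^2\tau$. Also, $\sigma_v=0$ always has conditional probability at least $\Lambda^{-2}$. Hence
$$\mu_G\big((g-g_0)^2\big)\le2\Lambda^2\mathcal E_G(g)\le2\Lambda^2\tau/t.$$
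Decompose
$$\operatorname{Cov}_G(f,g)=\mu_G\big((f-c)(g-g_0)\big)+\frac{\mu\big(g_0(u-Ru)\big)}z+\frac{\mu(g_0Ru)}z.$$
The first term has absolute value at most $K\|f\|_\infty/\sqrt t$. The second is $t\mu(g_0LRu)/z$. By Cauchy–Schwarz for the Dirichlet form and (3), its absolute value is at most $K\sqrt{\tau\mathcal N(u)}$.

For the third term, draw $X\sim\mu$ and $Y\sim R(X,\cdot)$. Then
$$\mathbb E\big(g_0(X)-g_0(Y)\big)^2=2\mu\big(g_0(I-R)g_0\big)\le2t\mathcal E_H(g_0).$$
The triangle inequality therefore gives
$$\mu(g_0^2Rw)^{1/2}=\big(\mathbb E\,g_0(X)^2w(Y)\big)^{1/2}\le\mu(g_0^2w)^{1/2}+K\sqrt\tau\le\sqrt z\,(1+K\sqrt\tau),$$
where we used $\mu(g_0^2w)=z\mu_G(g_0^2)$. By Cauchy–Schwarz, the third term has absolute value at most
$$(1+K\sqrt\tau)\,\mu\big((Ru)^2/(zRw)\big)^{1/2}.$$
Square the sum of the three bounds and use $\mu((Ru)^2/(zRw))\le\Lambda^2\mathcal N(u)\le K\|f\|_\infty^2$. Then apply (2). ∎

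## 4. Unbiasing boundaries

We now allow *free ports*. They are attached to variables by the same rule as other ports, but belong to no factor and do not affect the Gibbs measure. To *dissolve* a factor is to delete it and make its ports free.

An *ensemble* now specifies the variables, the factors and the free ports. It is *admissible* if its numbers of variables, ports and factors each lie between the original value minus $\ln^3n$ and the original value. Two facts are immediate from the definitions.

- Factors are exchangeable, and so are free ports of the same type. Dissolving a factor, or grouping free ports of suitable types into a new factor, gives another ensemble.
- Reveal a variable $v$ (either a fixed one or $v(p)$) and the set $\Pi$ of ports on it. Dissolve the factors meeting $\Pi$, and delete $v$ and $\Pi$. Conditionally on $(v,\Pi)$, the result is a sample from another ensemble. It is independent of the dissolved weights and of any twists at $v$.

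Measure distance between variables by the number of factors on a shortest path. Fix parameters $r,\Delta,\eta$.

The *neighbourhood* of a port $p$ is taken after removing the factor containing $p$, if there is one. It consists of the variables within distance $r$ of $v(p)$ and the factors touching a variable at distance less than $r$. The variables at distance exactly $r$ form its *boundary*, and the others form its *interior*.

The neighbourhood is *tame* if it is a tree, each of its variables has at most $\Delta$ ports, and each of its factors has $\kappa\le\Delta$. Port $p$ is *unbiased* under $\sigma$ if its neighbourhood is tame and, in that tree, the law of the root given the boundary spins is within $\eta$ of $\pi$ in $\ell^1$.

Let $\mathcal B$ be the event that more than $\eta n$ ports are not unbiased.

**Lemma 4.** For every $\eta>0$ there are $r,\Delta$ and $c>0$ such that $\mathbb E\mu_G(\mathcal B)\le e^{-cn}$ in every admissible ensemble.

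*Proof.* Let $G_j$ keep the first $j$ factors and dissolve the others. Write $Z_j$ and $\mu_j$ for its partition function and Gibbs measure. We use planting, as in [AC].

**Step 1. For every $\eta$ there are $r,\Delta,c$ with $\mathbb E[Z_j\mu_j(\mathcal B)]\le e^{-cn}$ for all $j$.**

Consider the measure $\mathbf Q(\cdot)=\mathbb E[Z_j\mu_j(\cdot)]$ on pairs $(G_j,\sigma)$.

For a spin glass, $\mathbb E\psi(x)=1$ for every $x$, so $\mathbf Q$ is a probability measure. Under it, $\sigma$ is uniform and independent of the port map, which has its usual law. Given both, the weights are independent with laws $\psi(\sigma_a)\mathbb P(d\psi)$.

For an antiferromagnet, every distribution $\varrho=(1+f)\pi$ satisfies
$$\sum_{x,y}\psi(x,y)\varrho(x)\varrho(y)=1+\langle f,Af\rangle_\pi\le1.\tag{6}$$
Suppose $\sigma$ has empirical distribution $\varrho$. Before reweighting, the vector $\mathbf x=(\sigma_p)_p$ is uniform among vectors with that empirical distribution. Each such vector has probability between $\prod_p\varrho(x_p)$ and $n^{O(1)}\prod_p\varrho(x_p)$.

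Let $\mathbf P_\varrho$ give the factors independent spin pairs with law proportional to $\psi\cdot(\varrho\otimes\varrho)$, and give the free ports independent spins with law $\varrho$. If there are $n'$ variables, then (6) yields
$$\mathbf Q(\sigma\text{ has empirical distribution }\varrho,\ \mathbf x\in E)\le n^{O(1)}e^{-n'\,\mathrm{KL}(\varrho\|\pi)}\,\mathbf P_\varrho(E).$$
Thus $\mathbf Q$ has polynomial total mass. Fix $y>0$. By Hoeffding's inequality, the following hold outside a set of exponentially small $\mathbf Q$-mass: $\varrho$ is within $y$ of $\pi$, and all counts of spin pairs and free spins are within $yn$ of their $\mathbf P_\pi$-means. Condition on such a pair $(\sigma,\mathbf x)$. The port map is then uniform among the spin-preserving $D$-to-one maps.

In both cases, explore breadth-first from a uniformly random port. Its neighbourhood, with weights and spins, is within $O(y)+o(1)$ in total variation of the tree process in which each factor is retained with probability $j/m$. By Jensen's inequality, discarding subtrees cannot increase the expression in (NR). So we may choose $r$, then $\Delta$, then $y$, to make the expected number of ports that are not unbiased at most $\eta n/2$.

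A variable lies in only $O(1)$ tame neighbourhoods. The number of unbiased ports therefore changes by $O(1)$ when we move one port, swap two ports, or resample the data at one variable or factor. (For spin glasses, generate each weight from an independent seed and the spins at its ports.) Azuma's inequality completes Step 1.

**Step 2. For every $y>0$, the probability that $Z_G\le e^{-yn}$ is exponentially small.**

Adding a factor multiplies the partition function by $\mu(\psi_a)\in[1/(C\kappa_a),\kappa_a]$. For antiferromagnets this uses $\mu(\sigma_v=0)\ge1/C$. Expose the port map and then the weights. The martingale increments of $\ln Z_j$ have bounded exponential moments, so
$$\mathbb P\big(|\ln Z_j-\mathbb E\ln Z_j|>yn\big)\le e^{-c(y)n}.\tag{7}$$

Fix a small $\vartheta>0$, and let $j_0$ be the number of factors minus $\lceil\vartheta n\rceil$. Then $\mathbb E\ln Z_G\ge\mathbb E\ln Z_{j_0}-C\vartheta n$. It suffices to prove that $\mathbb E\ln Z_{j_0}\ge-o(n)$.

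For $j<j_0$, put $\xi=Z_{j+1}/Z_j=\mu_j(\psi_{j+1})$. Let $\mathbb E_j$ condition on $G_j$ up to the names of its free ports. The new factor then uses uniformly random free ports, out of at least $\vartheta n$ of each type. By $\mathbb E\psi\equiv1$ or by (6), we have $\mathbb E_j\xi\le1+O(1/n)$.

The probability that two of its ports have intersecting tame neighbourhoods is $O(1/n)$. If the $k$ neighbourhoods are tame and disjoint, their roots are independent given the spins outside the interiors. If all $k$ ports are also unbiased, the conditional mean of $\psi_{j+1}$ is within $k\eta\kappa$ of $1$. Since $|\xi-1|\le\kappa$, it follows that
$$\mathbb E_j(\xi-1)^2\le C\big(\eta/\vartheta+\mu_j(\mathcal B)\big)+O(1/n).$$
Here $\eta$ is arbitrary, and $r,\Delta,c$ come from Step 1.

For $0<\theta\le1$, concavity of $\xi^\theta$ gives
$$\xi^{1+\theta}\le1+(1+\theta)(\xi-1)+\theta(\xi-1)^2.$$
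Using only $\mathbb E_j(\xi-1)^2\le C$, we get $\mathbb EZ_j^{1+2\theta}=O(e^{C\theta n})$ for $\theta\le1/2$. For small enough $\theta$, Cauchy–Schwarz and Step 1 then give $\mathbb E[Z_j^{1+\theta}\mu_j(\mathcal B)]\le1$. Therefore
$$\mathbb EZ_{j+1}^{1+\theta}\le\big(1+C\theta\eta/\vartheta+O(1/n)\big)\,\mathbb EZ_j^{1+\theta}+C,$$
and so $\mathbb EZ_{j_0}^{1+\theta}\le O(n)\,e^{C\theta\eta n/\vartheta}$.

We also have $\mathbb EZ_{j_0}\ge n^{-O(1)}$. For a spin glass this mean equals $1$. For an antiferromagnet, restrict to one empirical distribution $\varrho=\pi+O(1/n)$, so that (6) equals $1-O(n^{-2})$. Under $\mathbf P_\varrho$, the spin counts on factor ports deviate from proportion $\varrho$ by $O(\sqrt n)$ with probability at least $1/2$. The linearly many free ports cancel this deviation exactly with probability $n^{-O(1)}$, by Stirling's formula.

Hölder's inequality now gives
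$$\mathbb P\big(Z_{j_0}\ge\tfrac12\mathbb EZ_{j_0}\big)\ge\frac{(\frac12\mathbb EZ_{j_0})^{1+1/\theta}}{(\mathbb EZ_{j_0}^{1+\theta})^{1/\theta}}\ge n^{-O(1)}e^{-C\eta n/\vartheta}.$$
Since $\eta$ is arbitrary, (7) forces $\mathbb E\ln Z_{j_0}\ge-o(n)$. This proves Step 2.

The lemma follows from the two steps, because
$$\mathbb E\mu_G(\mathcal B)\le\mathbb P(Z_G\le e^{-cn/2})+e^{cn/2}\,\mathbb E[Z_G\mu_G(\mathcal B)].\qquad∎$$

Call a free port *isolated* if no other free port is attached within distance $2r$ of it. Define its *damping factor* by
$$\omega_p(\sigma)=\begin{cases}\eta&\text{if }p\text{ is isolated and unbiased under }\sigma,\\1&\text{otherwise.}\end{cases}$$

**Lemma 5.** For every $\delta\in(0,1/k)$ one can choose $\eta,r,\Delta$ so that the following hold for $H$ drawn from any admissible ensemble, with $\mu=\mu_H$.

**(a)** Let $Q$ be a set of free ports and $\varphi=\varphi'\prod_{p\in Q}e_p(\sigma_p)$. Suppose that $|e_p|\le1$ and $\pi(e_p)=0$, and that $\varphi'$ is a function of the other free ports with $|\varphi'|\le1$. Then there is a function $\tilde\varphi$ with
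$$\mu(\tilde\varphi)=\mu(\varphi),\qquad|\tilde\varphi|\le\prod_{p\in Q}\omega_p,\qquad\mathcal N_t(\varphi-\tilde\varphi)=O(1/t).$$

**(b)** Let $U$ consist of $2J$ free ports of each type, and let $Q\subseteq U$ with $|Q|\le J$. Let $X(H,\sigma)\in[0,1]$ be invariant under type-preserving permutations of $U$. Then
$$\mathbb E\mu\Big(X\prod_{p\in Q}\omega_p\Big)\le\delta^{|Q|}\,\mathbb E\mu(X)+\delta^J.$$

*Proof.* (a) Let $S$ be the union of the interiors belonging to the tame, isolated ports of $Q$. Put $\tilde\varphi=\mu(\varphi\mid\sigma_{S^c})$. These interiors are conditionally independent and carry no other free ports. This gives the first two claims.

Each interior has bounded size, and its nonzero weights are bounded above and below. Its Glauber chain is irreducible, because any spin can be set to $0$. So it has spectral gap $\Omega(1)$, and so does the product of these chains. Hence
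$$\operatorname{Cov}(\varphi-\tilde\varphi,g)^2\le\mu\big(\operatorname{Var}(g\mid\sigma_{S^c})\big)=O(\mathcal E(g)),$$
and (2) gives the third claim.

(b) First we count the ports that are not isolated. Except with negligible probability, every variable has at most $J$ ports. Exploring to depth $2r$ from all free ports then takes $(\ln n)^{O(1)}$ exposures. Each exposure meets a free port, or something already seen, with probability at most $n^{-1/2}$. So, except with negligible probability, at most $\sqrt J$ free ports are not isolated.

Next fix $j=\lceil\delta J/4\rceil$ ports of one type in $U$. Let $E$ be the event that all of them are isolated and none is unbiased. Using other ports of $U$, complete them to $j$ new factors, one for each. Call the resulting instance $H^+$. We claim that
$$\mathbb E\mu_H(E)\le C^j\big(\mathbb E\mu_{H^+}(E)\big)^{1/2}.$$
For a spin glass, this follows from $\mu_H\le\mu_{H^+}\prod_a\kappa_a^2$, with the product over the new factors, and Cauchy–Schwarz. For an antiferromagnet, set the $j$ root spins to $0$. This preserves $E$, loses at most a factor $C^j$ in probability, and makes every new weight at least $1/\kappa$.

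An isolated port has the same neighbourhood in $H$ and in $H^+$. By exchangeability of factors and Lemma 4,
$$\mathbb E\mu_{H^+}(E)\le(C\eta)^j+e^{-cn}.$$
Take a union bound over the at most $k2^{2J}$ choices of ports, and choose $\eta\le\delta/4$ small enough. Then, outside an event of $\mathbb E\mu$-probability at most $\delta^J$, the sum of $\omega_p$ over each type in $U$ is at most
$$2J\eta+\delta J/4+\sqrt J\le\delta J.$$

Finally, permute each type of $U$ uniformly at random. This preserves the law of $(H,\sigma)$, the value of $X$, and these sums. The ports of $Q$ are now drawn without replacement, each from at least $J$ remaining ports. When all the sums are at most $\delta J$, each draw has conditional mean damping factor at most $\delta$. ∎

## 5. The recursion

Choose $\rho<1$ and a basis $e_1,\dots,e_{q-1}$ of the mean-zero functions, with $|e_\gamma|\le1$. Define the matrix $A$ by $Ae_\gamma=\sum_{\gamma'}A_{\gamma\gamma'}e_{\gamma'}$. We require
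$$b\,\mathbb E[A^{\mathsf T}A]\preceq\rho I.\tag{8}$$

For an antiferromagnet, take a rescaled orthonormal eigenbasis. For a spin glass, start with any basis and take $\rho\in(\rho_{\rm KS},1)$. Put $\mathcal M(Y)=b\,\mathbb E[A^{\mathsf T}YA]$ and $Y=\sum_{i\ge0}\rho^{-i}\mathcal M^i(I)$. Then $\mathcal M(Y)\preceq\rho Y$, so changing basis by $Y^{1/2}$ and rescaling gives (8). Along a smooth path a single $\rho$ works, and these bases are uniformly well conditioned.

For a set $Q$ of free ports and labels $\gamma\in[q-1]^Q$, define the *monomial* $\chi_{Q,\gamma}=\prod_{p\in Q}e_{\gamma_p}(\sigma_p)$, of degree $|Q|$. A function of $i$ ports that is bounded by $1$ is a combination of monomials with total absolute coefficient at most $C^i$.

Given $\varepsilon\in(0,1)$ and $\delta\le\varepsilon/(kq)$, define for each ensemble
$$V_t(Q)=\sum_\gamma\mathbb E\mathcal N_t(\chi_{Q,\gamma}),\qquad\Phi_t=\max_{|Q|\le J}\varepsilon^{-|Q|}V_t(Q),\qquad\zeta=(q\delta)^J.$$
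Trivially $\Phi_t\le(q/\varepsilon)^J$.

Suppose the ensemble is admissible with at least $2J$ free ports of each type, and let $t\ge\delta^{-2J}$. Applying Lemma 5 to $J$ of the ports of a monomial, with $X=1$, gives
$$\mathbb E\mathcal N_t(\chi_{Q,\gamma})=O(\delta^J)\qquad\text{when }|Q|>J.\tag{9}$$
Therefore, for every $Q$,
$$V_t(Q)\le\varepsilon^{|Q|}\Phi_t+O(q^{|Q|}\delta^J).\tag{10}$$

A *cavity step* at a free port $p_0$ reveals $v=v(p_0)$ and the set $\Pi$ of ports on $v$. Let $\nu\ge1$ be the number of free ports in $\Pi$. Dissolve all factors meeting $\Pi$. For a spin glass, also dissolve the $\nu$ lowest-numbered other factors, to replenish the free ports. Then delete $v$ and $\Pi$.

The surviving free ports are *old* if they were free before the step, and *new* otherwise. The step is *clean* if $\nu=1$ and no factor has two ports in $\Pi$. If $|\Pi|\le J$, we call the resulting ensemble a *successor*.

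The number of free ports of a given type can decrease only in an unclean step for an antiferromagnet, and then by at most $D$.

**Proposition 6.** There are $\varepsilon,\tau,\rho'\in(0,1)$ with the following property. Fix $\delta\le\varepsilon/(kq)$ and let $t\ge\delta^{-2J}$. Suppose an ensemble has at least $4J$ free ports of each type, and that it and its successors are admissible. Then, for large $n$,
$$\Phi_{t/\tau}\le\rho'\max_{\text{clean successors}}\Phi_t+n^{-1/3}\max_{\text{all successors}}\Phi_t+O(\varepsilon^{-J}\zeta).$$

*Proof.* Fix $Q$ with $1\le j=|Q|\le J$, and fix $p_0\in Q$. For each labelling $\gamma$, write $\chi_{Q,\gamma}=\chi\,e(\sigma_{p_0})$.

**Step 1: removing the mean response.** For a spin glass, put $M=0$. For an antiferromagnet, $Ae=\lambda e$ with $\lambda\le0$. In that case fix a set $P$ of $J$ free ports outside $Q$ and put
$$M=\frac{b\lambda}J\sum_{p\in P}e(\sigma_p).$$
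In both cases define $f_\gamma=\chi\,(e(\sigma_{p_0})-M)$. The correction $M$ is needed because $b|\lambda|$ may exceed $1$. We claim that
$$V_{t/\tau}(Q)\le(1+o(1))\sum_\gamma\mathbb E\mathcal N_{t/\tau}(f_\gamma).\tag{11}$$

Only the antiferromagnet needs proof. Consider the $J+1$ functions $\chi\,e(\sigma_p)$, for $p\in P\cup\{p_0\}$, under the quadratic form $\mathbb E\mathcal N_{t/\tau}$. By exchangeability they have a common squared norm $a$ and a common pairwise inner product $a'$. Positivity gives $a'\ge-a/J$. Since $\lambda\le0$, the squared norm of $f_\gamma$ is at least $a+2b|\lambda|a'\ge(1-C/J)a$. This proves (11).

**Step 2: general estimates.** Perform the cavity step at $p_0$. The event $|\Pi|>J$ makes a negligible contribution to (11), so assume $|\Pi|\le J$. The successor $H$ then has at least $3J$ old ports of each type.

Use the notation of Lemma 3 with $f=f_\gamma$, and let $\Phi$ be the successor's value of $\Phi_t$. Below, $K$ denotes quantities of the form $(2^{|\Pi|}\prod_{a\in F}\kappa_a)^C$. All moments of $K$ are bounded, independently of $\varepsilon,\delta,\tau$.

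Write $\mathsf S$ for summing over $\gamma$ and taking expectation over $H$. In this expectation $\Pi$, the dissolved weights and any twists at $v$ are held fixed.

Let $Q^-=Q\setminus\Pi$, so $|Q^-|\ge j-\nu$. The function $\hat E[f_\gamma W]$ is the monomial on $Q^-$ multiplied by a combination of monomials on other ports. This combination has total absolute coefficient at most $K$. Each of its monomials uses only new ports and at most one port of $P$. If $g_\gamma$ is any part of $\hat E[f_\gamma W]$ whose monomials have degree at least $i$, then convexity and (10) give
$$\mathsf S\mathcal N(g_\gamma)\le K\big(\varepsilon^i\Phi+O(\zeta)\big).\tag{12}$$

Next consider $c=\mu(\hat E[f_\gamma W])/z$. Lemma 5(a) gives $c^2\le K\mu(\prod_{p\in Q^-}\omega_p)$. Let $\chi''$ be a monomial of degree $i$ on new ports. Apply Lemma 5(b) with $X=\mathcal N(\chi'')$ and a set $U\supseteq Q^-$ of old ports. Using (10) and $q\delta\le\varepsilon$, we get
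$$\mathsf S\big[c^2\mathcal N(\chi'')\big]\le K\big(\varepsilon^{|Q^-|+i}\Phi+O(\zeta)\big).\tag{13}$$

**Step 3: unclean steps.** By (5), (12) and (13),
$$\mathsf S\mathcal N^G_{t/\tau}(f_\gamma)\le K\big(\varepsilon^{j-\nu}\Phi+O(\zeta)\big).$$
A step is unclean with probability $O(\ln^3n/n)$, and $K\varepsilon^{-\nu}$ has second moment $O(1)$. By Cauchy–Schwarz, unclean steps contribute at most $o(n^{-1/3})\,\varepsilon^j\max\Phi+O(\zeta)$ to (11).

**Step 4: the linear term in a clean step.** Balance implies that
$$w=1+w_2,\qquad\hat E[e(\sigma_{p_0})W]=\sum_{p\text{ new}}(A_pe)(\sigma_p)+h_2.$$
Here $w_2$ and $h_2$ contain only monomials of degree at least two, on new ports. The operator $A_p$ has the law of $A$ if the factor of $p$ touched $v$, and is zero otherwise. With twists, every $A_p$ is zero.

Thus $u=u_1^\circ+u_2^\circ$, where
$$u_1=\chi\Big(\sum_{p\text{ new}}(A_pe)(\sigma_p)-M\Big),\qquad u_2=\chi\,(h_2-Mw_2)-cw_2.$$
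Put $\Theta=\varepsilon^j\Phi$. Every monomial of $u_1$ has degree exactly $j$. Together with (12) and (13), this gives
$$\mathsf S\mathcal N(u_1)\le K\Theta,\qquad\mathsf S\mathcal N(u_2)\le K\big(\varepsilon\Theta+O(\zeta)\big).\tag{14}$$

After averaging over the dissolved weights, we have the sharper bound
$$\mathbb E_\psi\,\mathsf S\mathcal N(u_1)\le(1+o(1))\,\rho\,\frac{|\Pi|-1}d\,\Theta.\tag{15}$$

For a spin glass, translate the argument at port $p$ of its weight by a uniform group element. This averages $A_pe$ to zero and leaves every other $A_{p'}$ unchanged. So the cross terms between distinct ports vanish. By (8), each of the $(k-1)(|\Pi|-1)$ diagonal terms is at most $(\rho/b)V_t(Q^-\cup\{p\})\le(\rho/b)\Theta$. This proves (15) for spin glasses.

For an antiferromagnet, $u_1$ is a combination of the exchangeable functions $\chi\,e(\sigma_p)$. It has $b$ coefficients equal to $\lambda$ and $J$ coefficients equal to $-b\lambda/J$. These coefficients sum to zero. Define $a,a'$ as in Step 1, now for the form $\mathbb E\mathcal N$ of the successor. Then
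$$\mathbb E\mathcal N(u_1)=\lambda^2(b+b^2/J)(a-a')\le(1+C/J)\rho a.$$
Summing over the labels proves (15), since $|\Pi|-1=d$.

**Step 5: the denominator in (4).** We have
$$\frac1{z\,Rw}\le1+K\big(|\mu(w_2)|+|Rw_2|\big).$$
Let $\chi'$ be a monomial of $u_1$ and $\chi''$ a monomial of $w_2$. The first uses at most one new port, and the second uses at least two. Choose a port $p$ of $\chi''$ that is not used by $\chi'$.

Put $Y=(R\chi'^{\circ})^2$. Then $Y\le4$, and $\mu(Y)\le\mathcal N(\chi')$ by (3). Apply Lemma 5(a) to $\chi''$ and the single port $p$. It gives $|\mu(\chi'')|\le\mu(\omega_p)$. With (3), it also gives $|R\chi''|\le R\omega_p$ up to an error of $L^2$-norm $O(t^{-1/2})$. By reversibility,
$$\mu\big(Y(|\mu(\chi'')|+|R\chi''|)\big)\le\mu\big((\mu(Y)+RY)\,\omega_p\big)+O(\delta^J).$$

Now apply Lemma 5(b) with $X=(\mu(Y)+RY)/8$. Take $U$ to consist of $p$ and old ports not used by $\chi'$. There are enough such ports because $\chi'$ has degree at most $J$. The expectation of the last display is then at most $2\delta\,\mathbb E\mathcal N(\chi')+O(\delta^J)$.

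Expand $u_1$ and $w_2$ into monomials, use convexity, and sum over the labels. This gives
$$\mathsf S\,\mu\!\left(\frac{(Ru_1^\circ)^2}{z\,Rw}\right)\le\mathsf S\mathcal N(u_1)+K\big(\delta\Theta+O(\zeta)\big).\tag{16}$$

**Step 6: conclusion.** Fix $\theta>0$ with $(1+\theta)\rho<1$. In (4), use
$$(Ru)^2\le(1+\theta)(Ru_1^\circ)^2+(1+1/\theta)(Ru_2^\circ)^2.$$
Apply (14)–(16), together with $\mathbb E(|\Pi|-1)\le d+o(1)$. Clean steps then contribute at most
$$\big[(1+\theta)\rho+C(\varepsilon+\delta+\sqrt\tau)+o(1)\big]\,\varepsilon^j\max_{\text{clean}}\Phi+O(\zeta)$$
to (11). The constant $C$ does not depend on $\varepsilon,\delta,\tau$, and $\delta\le\varepsilon$. So for small $\varepsilon$ and $\tau$ the bracket is at most some $\rho'<1$. Add the bound from Step 3, divide by $\varepsilon^j$, and maximise over $Q$. ∎

**Proposition 7.** For every $B$ there is $T=n^{O(1)}$ such that, for each factor $a$ of the original ensemble and all large $n$,
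$$\mathbb E\sup_{f=f(\sigma_a),\ |f|\le1}\mathcal N_T^G(f)\le n^{-B}.$$

*Proof.* **Iterating the recursion.** First consider an ensemble that differs from the original by $O(J)$ variables, ports and factors, and has at least $5J$ free ports of each type. Choose $\ell=O(J)$ with $((1+\rho')/2)^\ell\le\delta^J$. Put
$$t_i=\delta^{-2J}\tau^{-(\ell-i)},\qquad T=t_0=n^{O(1)}.$$
Passing to a successor $\ell$ times changes only $O(J^2)$ objects, so all these ensembles are admissible.

Let $\Psi_i$ be the maximum of $n^{-h/4}\Phi_{t_i}$ over all sequences of $i$ successors, where $h$ counts the unclean steps in the sequence. If at least $4J$ free ports of each type remain, Proposition 6 applies. Otherwise $h>J/D$, and $n^{-h/4}\Phi_{t_i}$ is negligible by the trivial bound on $\Phi$. Hence
$$\Psi_i\le(\rho'+n^{-1/12})\Psi_{i+1}+O(\varepsilon^{-J}\zeta).$$
Since $\Psi_\ell\le(q/\varepsilon)^J$, we obtain $\Psi_0=O((q\delta/\varepsilon)^J)$. Together with (9), this shows that every monomial $\chi$ on the free ports satisfies
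$$\mathbb E\mathcal N_T(\chi)=O\big((q\delta/\varepsilon)^J\big).\tag{17}$$

**Creating the free ports.** We now reduce the original instance $G$ to such an ensemble.

For a spin glass, dissolve $5J$ fixed factors, including $a$.

For an antiferromagnet, delete $5J$ variables one at a time and dissolve their factors. Start with the variable at the first port of $a$, and then always take the lowest-numbered remaining variable. A deletion creates $D$ free ports unless the variable carries a loop or a free port. That exception has conditional probability $O(J/n)$ and loses at most $D$ free ports. So at least $5J$ free ports result, except with negligible probability.

Call the resulting instance $H$. Apply (5) with $t=T$ and $\tau=1$, once for a spin glass and $5J$ times for an antiferromagnet. This replaces $f$ by a function of the at most $CJ$ free ports of $H$. Expanding that function in monomials gives
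$$\sup_f\mathcal N_T^G(f)\le K_0\Big(\sum_\chi\mathcal N_T^H(\chi)+T^{-1/2}\Big).$$
The sum has at most $C^J$ terms. The quantity $K_0$ depends only on the dissolved weights, and $\mathbb EK_0\le C^J$.

By (17), the expectation is $O((C\delta/\varepsilon)^J)$. Neither $C$ nor $\varepsilon$ depends on $\delta$. Choose $\delta$ so that $C\delta/\varepsilon\le e^{-B-1}$. ∎

## 6. Proof of Theorem 1

Let $\mu_i=\mu_{G,i/N}$, and let $P_i=I-L_i/n$ be its Glauber kernel. Since $\mu_iP_i=\mu_i$, the error telescopes:
$$\mu_G^{\rm alg}-\mu_N=\sum_{i=1}^N(\mu_{i-1}-\mu_i)P_i\cdots P_N.\tag{18}$$

Let $\mathcal H_i$ be the $s$-derivative of the logarithm of the unnormalised Gibbs weight at $s=i/N$. It is a sum over factors $a$ of functions of $\sigma_a$, each bounded by $C\kappa_a^2$. For antiferromagnets, this uses the fact that each variable's term can be split equally among its $D$ ports.

The first two $s$-derivatives of the log-weight are bounded by $\Gamma=C\sum_a\kappa_a^4$, and $\mathbb E\Gamma^2=O(n^2)$. Suppose $\Gamma\le N$. Taylor expansion gives
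$$\frac{d\mu_{i-1}}{d\mu_i}=1-\frac{\mathcal H_i^\circ}N+O\Big(\frac{\Gamma^2}{N^2}\Big),\qquad\max_\sigma\|P_j(\sigma,\cdot)-P_i(\sigma,\cdot)\|_1=O\Big(\frac{|j-i|\,\Gamma}N\Big).$$

Take $T$ from Proposition 7 with exponent $2B+4$, and put $S=\lceil nT\rceil$. We have $(1-x/n)^{2S}\le1/(1+Tx)$ for $x\in[0,n]$. The spectral theorem therefore gives
$$\|P_i^S\mathcal H_i^\circ\|_{L^2(\mu_i)}^2\le\mathcal N_T(\mathcal H_i).$$

In the $i$-th term of (18), replace the first $S$ kernels by $P_i^S$. The remaining kernels contract the $\ell^1$-norm. So this term has norm at most
$$\frac{\mathcal N_T(\mathcal H_i)^{1/2}}N+O\Big(\frac{S^2\Gamma^2}{N^2}\Big).$$
Fewer than $S$ terms have too few kernels for this argument, and each of them has norm $O(\Gamma/N)$. Altogether,
$$\|\mu_G^{\rm alg}-\mu_N\|_1\le\frac1N\sum_{i=1}^N\mathcal N_T(\mathcal H_i)^{1/2}+O\Big(\frac{S^2\Gamma^2}N\Big).$$
This bound holds trivially when $\Gamma>N$.

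By the triangle inequality, Cauchy–Schwarz and Proposition 7,
$$\mathbb E\,\mathcal N_T(\mathcal H_i)^{1/2}\le Cm\,(\mathbb E\kappa^4)^{1/2}\,n^{-B-2}=O(n^{-B-1}).$$
The expected error is thus $O(n^{-B-1}+S^2n^2/N)$. For large $n$, this is at most $n^{-B}$ once $N\ge S^2n^{B+3}$. Since $S=n^{O(1)}$, the theorem follows. ∎
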